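# A sharp criterion for linear chemical distance in long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join distinct $x,y\in\mathbb Z^d$ independently with probability $p(x-y)$. Berger proved that the graph distance is at least linear in the Euclidean distance if $p(v)$ decays like $|v|^{-s}$ with $s>2d$. We prove this for every kernel satisfying
$$\int_1^\infty\Big(r^d\sum_{|v|\ge r}p(v)\Big)^{2/(d+1)}\frac{dr}{r}<\infty .$$
The condition is also necessary when nearest-neighbour edges are open, with no regularity assumption on $p$. It is necessary as well throughout the supercritical phase of lattice-symmetric irreducible kernels that are $O(|v|^{-2d})$. We give two-sided estimates for the loss of linearity when the integral diverges. In particular, the distance exponent at $s=2d$ satisfies $1-\theta(\beta)\asymp\beta^{2/(d+1)}$ as $\beta\downarrow0$.

## 1. Introduction

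Let $d\ge1$ and let $p:\mathbb Z^d\setminus\{0\}\to[0,1]$ satisfy $p(v)=p(-v)$. Each edge $\{x,y\}$ is open independently with probability $p(x-y)$. Let $D$ be the graph distance in the open graph, and $|\cdot|$ the Euclidean norm. We call $p$ *lattice-symmetric* if it is invariant under permutations and sign changes of the coordinates.

### 1.1 Previous results

Berger [6], improving on [5, 7], proved that if $p(v)=O(|v|^{-s})$ for some $s>2d$, then almost surely
$$\liminf_{|x|\to\infty}\frac{D(0,x)}{|x|}>0. \tag{1}$$
The strongest later results known to me are the following.

* Lüchtrath [11] extended (1) to dependent spatial graphs, still assuming a polynomial margin in the decay of long edges. For the present model, he bounded the probability that $D(0,x)<c|x|$ for some $|x|\ge n$ by $n^{2d-s+o(1)}$.
* Bäumler [4] proved a linear upper bound and a shape theorem in the supercritical phase, again for $s>2d$.
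* At $s=2d$, consider
$$p_\beta(v)=1-\exp\Big(-\beta\int_{[0,1)^d}\int_{v+[0,1)^d}|y-z|^{-2d}\,dy\,dz\Big),$$
for which nearest-neighbour edges are open. Bäumler [2], extending the one-dimensional work of Ding and Sly [8], proved that $\mathbb ED(0,x)\asymp|x|^{\theta(\beta)}$ with $0<\theta(\beta)<1$. In [3] he proved that $\theta$ is continuous, and that $\theta(\beta)=1-\beta+o(\beta)$ as $\beta\downarrow 0$ when $d=1$. For $d\ge2$ he noted the bound $\theta(\beta)\le1-c\beta$ for small $\beta$, but did not determine the order of $1-\theta(\beta)$.

For $d\ge2$, these results do not decide (1) for kernels between the two regimes, such as $|v|^{-2d}(\log|v|)^{-\rho}$ with $\rho>0$.

### 1.2 New results

Put
$$\alpha=\frac2{d+1},\qquad \phi(t)=\min(1,t^\alpha),\qquad V_k=\{v\in\mathbb Z^d:2^k\le|v|<2^{k+1}\},$$
$$\epsilon_k=2^{kd}\sum_{v\in V_k}p(v),\qquad \tau_k=2^{kd}\sum_{|v|\ge2^k}p(v)\qquad(k\ge0).$$
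Our criterion is
$$\sum_{k\ge0}\epsilon_k^{\,2/(d+1)}<\infty. \tag{$*$}$$
Since $\tau_k=\sum_{j\ge k}2^{(k-j)d}\epsilon_j$ and $\alpha\le1\le d\alpha$, we have
$$\epsilon_k^\alpha\le\tau_k^\alpha\le\sum_{j\ge k}2^{k-j}\epsilon_j^\alpha. \tag{2}$$
So $(*)$ is equivalent to $\sum_k\tau_k^\alpha<\infty$, and hence to the condition in the abstract.

Let $\mathcal G_k$ be the graph of open edges of length less than $2^k$, and let $D_k$ be its graph distance. A converse to (1) needs some connectivity assumption. We use the following one.

> **(H)** For some $k_0$, the graph $\mathcal G_{k_0}$ almost surely has a unique infinite component $\mathcal C$, and $\mathbb ED_{k_0}(\hat0,\hat e_i)<\infty$ for $i=1,\dots,d$.

Here $e_i$ are the coordinate vectors, and $\hat x$ is the point of $\mathcal C$ closest to $x$ in the sup norm, with ties broken lexicographically.

If nearest-neighbour edges are open, (H) holds with $k_0=1$ and $\mathcal C=\mathbb Z^d$. It also holds if $d\ge2$ and $p=1-e^{-\beta J}$, where $J(v)=O(|v|^{-2d})$ is lattice-symmetric and irreducible and $\beta>\beta_c(J)$; see Section 4.

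**Theorem 1.**

(a) *If $(*)$ holds, there are $c,C\in(0,\infty)$ such that for all $n\ge1$,*
$$\mathbb P\big(\exists x:\ |x|\ge n,\ D(0,x)\le c|x|\big)\le C\sum_{k\ge1}\epsilon_k\exp(-n/2^{k+3}). \tag{3}$$
*In particular, $\liminf_{|x|\to\infty}D(0,x)/|x|\ge c$ almost surely.*

(b) *If $(*)$ fails and (H) holds, then $\liminf_{|x|\to\infty}D(0,x)/|x|=0$ almost surely on the event that $0$ is connected to $\mathcal C$. If $p$ is also lattice-symmetric, then $\mathbb ED(\hat0,\hat x)=o(|x|)$.*

Thus, **for an arbitrary kernel with open nearest-neighbour edges, (1) holds if and only if $(*)$ holds.** For $d=1$, $(*)$ is the familiar condition $\sum|v|p(v)<\infty$. For $d\ge2$, its natural analogue $\sum|v|^dp(v)<\infty$ is necessary but not sufficient.

The same sum measures how far the distance is from linear.

**Theorem 2.** *There are $c,C\in(0,\infty)$, depending only on $d$, with the following property. Let $x\ne0$ and $K=\lfloor\log_2|x|\rfloor$. For every $p$,*
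$$\mathbb ED(0,x)\ge\frac{|x|}{48}\exp\Big(-C\sum_{k=0}^K\phi(\tau_k)\Big). \tag{4}$$
*If $p$ is lattice-symmetric and nearest-neighbour edges are open, then*
$$\mathbb ED(0,x)\le2\sqrt d\,|x|\exp\Big(-c\sum_{k=1}^K\phi(\epsilon_k)\Big). \tag{5}$$

If $(\epsilon_k)$ is bounded, then by (2) both sums are comparable to $\sum_{k\le K}\epsilon_k^\alpha$, up to bounded additive errors.

**Corollary 3.** *Suppose nearest-neighbour edges are open.*

(i) *If $p(v)\asymp|v|^{-2d}(\log|v|)^{-\rho}$ for large $|v|$, with $\rho\ge0$, then (1) holds if and only if $\rho>(d+1)/2$. Moreover, as $|x|\to\infty$,*
$$\log\frac{|x|}{\mathbb ED(0,x)}\asymp\begin{cases}(\log|x|)^{1-2\rho/(d+1)},&\rho<(d+1)/2,\\ \log\log|x|,&\rho=(d+1)/2.\end{cases}$$

(ii) *In every dimension, $1-\theta(\beta)\asymp\beta^{2/(d+1)}$ for $0<\beta\le1$. In particular, for $d\geq 2$ the right derivative of $\theta$ at $0$ is $-\infty$.*

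(iii) *If $p(v)\asymp|v|^{-s}$ with $s>2d$, then for every sufficiently small $c>0$ the probability in (3) is of exact order $n^{2d-s}$.*

### 1.3 Related ideas

The integral in our criterion recently appeared in another problem. Baslingker, Spivak and Virág [1a, 1b] showed that, applied to the tail of the weights, it characterizes linear growth of last-passage times and of greedy lattice animals. This sharpened results of Martin [12] and of Ganguly, Ginsburg and Nam [9]. The proof in [1b] inserts one scale at a time and sums a geometric series using the continuum form of Lemma 4 below. Proposition 6 uses the same devices.

Gouéré and Marchand [10] used greedy paths to prove linear growth in a continuum first-passage model. The qualitative part of Theorem 1(a) can presumably also be deduced from [1b] by their method. We do not use the theorems of these papers. In our problem each scale changes the metric in which the next scale is used, so the gains multiply. Theorems 1(b) and 2 require control of this changing metric.

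The exponent $2/(d+1)$ has a simple explanation. A path of length $r/\delta$ can move sideways by $r/\sqrt\delta$ at an extra cost of order $r$. It can therefore search a volume $r^d\delta^{-(d+1)/2}$ for an edge of length about $r=2^k$. Such edges have density of order $\epsilon_kr^{-d}$, so scale $k$ saves a fraction $\delta\approx\epsilon_k^{2/(d+1)}$ of the distance.

## 2. Lower bounds on the distance

We use the convention $e^{-\infty}=0$.

### 2.1 Two lemmas

**Lemma 4.** *There is $C_0=C_0(d)\ge1$ such that, for $\delta,\lambda\in(0,1]$ and $\zeta\in\mathbb R^d$ with $|\zeta|\le\lambda$,*
$$\sum_{z\in\mathbb Z^d}e^{\zeta\cdot z-\lambda(1+\delta)|z|}\le C_0\lambda^{-d}\delta^{-1/\alpha}.$$
*In particular, $\sum_ze^{-|z|/2^k}\le C_02^{(k+1)d}$ for $k\ge0$.*

*Proof.* By convexity in $\zeta$, we may take $\zeta=\lambda\xi$ with $|\xi|=1$. The exponent is $3$-Lipschitz in $z$, so the sum is at most $e^{3\sqrt d}$ times the corresponding integral over $\mathbb R^d$. That integral equals
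$$(d-1)!\,\lambda^{-d}\int_{\mathbb S^{d-1}}(1+\delta-\xi\cdot\omega)^{-d}\,d\omega .$$
For $d=1$ the spherical integral is at most $2/\delta$. For $d\ge2$, use $1-\cos\psi\ge\psi^2/5$ on $[0,\pi]$ to bound it by a constant times
$$\int_0^\infty\psi^{d-2}(\delta+\psi^2/5)^{-d}\,d\psi=C(d)\,\delta^{-(d+1)/2}.$$
For the last assertion take $\zeta=0$, $\delta=1$ and $\lambda=2^{-k-1}$. ∎

The next lemma is a standard exploration argument, in the style of the Hammersley and Simon–Lieb inequalities. For $S\subset\mathbb Z^d$, let $D_l^S$ be the distance in $\mathcal G_l$ after deleting all edges with an endpoint in $S$. If $D_k(0,a)<\infty$, define the finite set
$$S_a=\{z:D_k(0,z)\le D_k(0,a)\}.$$

**Lemma 5.** *Let $0\le k<l$.*

(i) *If $D_l(0,x)<D_k(0,x)$, there is an open edge $\{a,b\}$ with $2^k\le|b-a|<2^l$ and $D_k(0,a)<\infty$ such that*
$$D_l(0,x)\ge D_k(0,a)+D_l^{S_a}(b,x).$$

(ii) *Let $|b-a|\ge2^k$ and $t>0$. Let $F$ be a nonnegative measurable functional of a metric that is nonincreasing in the metric. Then*
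$$\mathbb E\big[e^{-tD_k(0,a)}\mathbf 1_{\{a,b\}\text{ open}}F(D_l^{S_a})\big]\le\mathbb E\big[e^{-tD_k(0,a)}\big]\,p(b-a)\,\mathbb EF(D_l),$$
*where the integrand is zero if $D_k(0,a)=\infty$.*

*Proof.* (i) Let $(a,b)$ be the first edge of length at least $2^k$ on a $D_l$-geodesic from $0$ to $x$. Then $D_l(0,a)=D_k(0,a)$. Every vertex $z$ after $a$ on the geodesic satisfies $D_k(0,z)\ge D_l(0,z)>D_k(0,a)$, so it lies outside $S_a$.

(ii) The event $\{D_k(0,a)=m,\ S_a=S\}$ is determined by the edges shorter than $2^k$ with an endpoint in $S$. The metric $D_l^S$ is determined by the edges with no endpoint in $S$. The edge $\{a,b\}$ belongs to neither family, since it has length at least $2^k$ and $a\in S$. These three objects are therefore independent. Use $D_l^S\ge D_l$ and sum over $m$ and $S$. ∎

### 2.2 The multiscale estimate

Set
$$\delta_k=(16e\,2^dC_0\,\tau_k)^\alpha\in[0,\infty],$$
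and call $k$ *light* if $\delta_k\le1/2$. Define $t_0=1$ and
$$t_{k+1}=\begin{cases}t_k(1+\delta_k)/2,&k\text{ light},\\ t_k,&\text{otherwise}.\end{cases}$$
In both cases $2t_{k+1}/t_k\le\exp(2\min(1,\delta_k))$. Hence, for some $C_1=C_1(d)$,
$$2^kt_k\le\exp\Big(C_1\sum_{j<k}\phi(\tau_j)\Big). \tag{6}$$

**Proposition 6.** *For every $p$, every $l\ge0$ and every $x\in\mathbb Z^d$,*
$$\mathbb Ee^{-t_lD_l(0,x)}\le16\,e^{-|x|/2^l}.$$

*Proof.* We use strong induction on $l$. If there is no light $k<l$, then $t_l=1$, and the claim follows from $D_l(0,x)\ge|x|/2^l$.

Otherwise let $k$ be the largest light index below $l$. Put $\delta=\delta_k$ and $\lambda=2^{-k-1}\ge2^{-l}$. Then $t_l=t_k(1+\delta)/2$. Define
$$G(x)=\mathbb Ee^{-t_lD_k(0,x)},\qquad \widetilde G(x)=\mathbb Ee^{-t_lD_l(0,x)}.$$
Since $(1+\delta)/2\le3/4$, Jensen's inequality and the induction hypothesis give
$$G(x)\le\big(16e^{-|x|/2^k}\big)^{(1+\delta)/2}\le8e^{-\lambda(1+\delta)|x|}. \tag{7}$$
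If $\delta=0$, then $\widetilde G=G$ and we are done. So assume $\delta>0$.

Let $q(v)=p(v)\mathbf 1_{2^k\le|v|<2^l}$, and let $Q=G*q$ be the convolution on $\mathbb Z^d$. By Lemma 5(i),
$$e^{-t_lD_l(0,x)}\le e^{-t_lD_k(0,x)}+\sum_{a,b:\ 2^k\le|b-a|<2^l}e^{-t_lD_k(0,a)}\,\mathbf 1_{\{a,b\}\text{ open}}\,e^{-t_lD_l^{S_a}(b,x)}.$$
Taking expectations and using Lemma 5(ii), we get
$$\widetilde G\le G+Q*\widetilde G. \tag{8}$$
Let $|\zeta|\le2^{-l}$. Then $e^{\zeta\cdot v}\le e$ on the support of $q$. So (7) and Lemma 4 give
$$\sum_zQ(z)e^{\zeta\cdot z}\le8C_0\lambda^{-d}\delta^{-1/\alpha}\cdot e\,2^{-kd}\tau_k=\tfrac12. \tag{9}$$
Taking $\zeta=0$ and using $\widetilde G\le1$, we find $Q^{*m}*\widetilde G\le2^{-m}$. Iterating (8) therefore yields $\widetilde G\le\sum_{m\ge0}Q^{*m}*G$.

By (7), $e^{\zeta\cdot z}G(z)\le8$ for all $z$. Together with (9), this gives
$$e^{\zeta\cdot x}\widetilde G(x)\le8\sum_{m\ge0}2^{-m}=16.$$
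Choose $\zeta$ with $\zeta\cdot x=2^{-l}|x|$. ∎

### 2.3 Proof of Theorem 1(a)

Opening all nearest-neighbour edges can only decrease $D$, and it changes no $\epsilon_k$ with $k\ge1$. So assume that they are open. By $(*)$, (2) and (6),
$$L:=\sup_k2^kt_k\in[1,\infty).$$
In this proof, constants $C$ depend only on $d$ and $L$. For $k\ge1$ put
$$X_k(b,y)=\exp\Big(\frac{|y-b|/2-LD_k(b,y)}{2^k}\Big),\qquad Y_k(b)=\sup_yX_k(b,y).$$
Proposition 6 gives $\mathbb EX_k(b,y)\le16e^{-|y-b|/2^{k+1}}$.

The function $\log X_k(b,\cdot)$ changes by at most $(L+1)2^{-k}$ between nearest neighbours. Averaging over the cube $y+\{0,\dots,2^k-1\}^d$ and then taking the supremum over $y$ gives
$$Y_k(b)\le e^{d(L+1)}2^{-kd}\sum_zX_k(b,z).$$
Lemma 4 and Jensen's inequality now yield
$$\mathbb EY_k(b)\le C,\qquad\sum_a\mathbb E\big[X_k(0,a)^{1/2}\big]\le C2^{kd}. \tag{10}$$

Take $c=1/(4L)$. Let $E_k$ be the event that some $x$ with $|x|\ge n$ satisfies
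$$D_{k+1}(0,x)\le c|x|<D_k(0,x).$$
Since $D=\min_kD_k$ and $D_1(0,x)\ge|x|/2>c|x|$, the event in (3) is contained in $\bigcup_{k\ge1}E_k$.

On $E_k$, Lemma 5(i) provides an open edge $\{a,b\}$ with $b-a\in V_k$ and
$$\frac n4\le\frac{|x|}2-LD_{k+1}(0,x)\le\Big(\frac{|a|}2-LD_k(0,a)\Big)+2^k+\Big(\frac{|x-b|}2-LD_{k+1}^{S_a}(b,x)\Big).$$
Divide by $2^{k+1}$ and exponentiate. Writing $Y_{k+1}^S$ for $Y_{k+1}$ computed with $D_{k+1}^S$, we obtain
$$e^{n/2^{k+3}}\mathbf 1_{E_k}\le e^{1/2}\sum_{a,b:\ b-a\in V_k}X_k(0,a)^{1/2}\,\mathbf 1_{\{a,b\}\text{ open}}\,Y_{k+1}^{S_a}(b).$$
By Lemma 5(ii) and (10), the right side has expectation at most $C2^{kd}\sum_{v\in V_k}p(v)=C\epsilon_k$. Summing the resulting bounds on $\mathbb P(E_k)$ proves (3).

Condition $(*)$ implies $\sum_k\epsilon_k<\infty$. So the right side of (3) tends to zero as $n\to\infty$, by dominated convergence. The events in (3) decrease in $n$, and the almost sure statement follows. ∎

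### 2.4 Proof of (4)

If $|x|<8$, use $D(0,x)\ge1$. Otherwise $K\ge3$, and we claim that
$$\mathbb ED(0,x)\ge\frac1{6t_{K-2}}. \tag{11}$$
If there is no light $k\le K-3$, then $t_{K-2}=1$ and (11) is trivial. Otherwise let $k$ be the largest such index. Then $t_k\le2t_{K-2}$ and $|x|\ge8\cdot2^k$.

Suppose $D(0,x)\le1/t_k$. Then either $D_k(0,x)\le1/t_k$, or some $a$ with $D_k(0,a)\le1/t_k$ is an endpoint of an open edge of length at least $2^k$. Such edges are independent of $\mathcal G_k$. By Markov's inequality, Proposition 6 and Lemma 4,
$$\mathbb P\big(D(0,x)\le1/t_k\big)\le16e^{-7}+16e\,C_02^{(k+1)d}\cdot2^{-kd}\tau_k=16e^{-7}+\delta_k^{1/\alpha}\le\tfrac23.$$
Hence $\mathbb ED(0,x)\ge1/(3t_k)$, which proves (11). Now (4) follows from (6) and $2^{K-2}>|x|/8$. ∎

## 3. Upper bounds on the distance

Assume (H) throughout this section. For $k\ge k_0$ define
$$f_k(x)=\mathbb ED_k(\hat0,\hat x),\qquad h_k(v)=1+\mathbb E\big[D_k(\hat0,\hat v)\mathbf 1_{\{0,v\}\not\subset\mathcal C}\big].$$
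The map $x\mapsto\hat x$ commutes with translations of the configuration. So $f_k$ is even and subadditive, and it is nonincreasing in $k$. By (H) there is $\bar\nu<\infty$ such that
$$f_k(x)\le\bar\nu|x|\qquad(k\ge k_0,\ x\in\mathbb Z^d). \tag{12}$$

If $v\in V_k$ and the edge $\{y,y+v\}$ is open, then
$$D_{k+1}(\hat y,\widehat{y+v})\le1+D_k(\hat y,\widehat{y+v})\mathbf 1_{\{y,y+v\}\not\subset\mathcal C}. \tag{13}$$
The right side is determined by $\mathcal G_k$ and has mean $h_k(v)$. Thus $h_k(v)$ bounds the mean cost of using such an edge. If nearest-neighbour edges are open, then $h_k\equiv1$.

### 3.1 The gain from one scale

We compare $f_k$ with an ellipsoidal norm, allowing an additive error. This avoids any need for information about the curvature of the true limit shape.

**Lemma 7.** *Let $\gamma\in(0,1]$ and $\Lambda\ge1$. There is $c_*=c_*(d,\gamma,\Lambda)\in(0,1/2]$ with the following property.*

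*Let $k\ge k_0$, $r=2^k$, $\nu>0$ and $\delta\in[0,1]$. Let $A$ be an invertible linear map with $\|A\|,\|A^{-1}\|\le\Lambda$. Let $x\in\mathbb Z^d\setminus\{0\}$, $w=Ax/|Ax|$ and $V\subset V_k$. Suppose that*

1. *$f_k(y)\le\nu(|Ay|+\gamma r/4)$ for all $y\in\mathbb Z^d$;*
2. *$h_k(v)\le\nu(w\cdot Av-\gamma r)$ for all $v\in V$;*
3. *$r^d\sum_{v\in V}p(v)\ge\delta^{1/\alpha}$.*

*Then*
$$f_{k+1}(x)\le\nu\big((1-c_*\delta)|Ax|+\gamma r\big).$$

*Proof.* The case $\delta=0$ follows from assumption 1, so let $\delta>0$. Put
$$R=2\sqrt d\,\Lambda r,\qquad W=\frac R{\sqrt\delta},\qquad \ell=\frac{18W^2}{\gamma r},\qquad N=\Big\lfloor\frac{|Ax|}{4\ell}\Big\rfloor.$$
Then $R\le W\le\ell$, and $|Av|\le R$ for $v\in V_k$. Write $Ay=\sigma(y)w+\pi(y)$ with $\pi(y)\perp w$. In particular, $\sigma(x)=|Ax|$ and $\pi(x)=0$.

*Finding edges.* For $0\le i<N$, let $Z_i$ be the set of lattice points in the cylinder
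$$\{y\in\mathbb R^d:\ (4i+1)\ell\le\sigma(y)\le(4i+2)\ell,\ |\pi(y)|\le W\}.$$
Rounding $y$ to a nearest lattice point moves $Ay$ by at most $\Lambda\sqrt d/2\le R/4$. So the unit cubes centred on $Z_i$ cover the concentric cylinder of half the length and half the radius. Comparing volumes gives
$$\#Z_i\ge c(d)\Lambda^{-d}\ell W^{d-1}\ge c_1r^d\delta^{-1/\alpha},$$
with $c_1=c_1(d,\gamma,\Lambda)>0$.

Call $i$ *useful* if some edge $\{y,y+v\}$ with $y\in Z_i$ and $v\in V$ is open. Assumption 2 implies $\sigma>0$ on $V$, so different pairs $(y,v)$ give different edges. By assumption 3, each $i$ is useful with probability at least $c_2=1-e^{-c_1}$. The number $M$ of useful indices therefore satisfies
$$\mathbb EM\ge c_2\frac{|Ax|}{4\ell}-1. \tag{14}$$

*Joining them.* For each useful index, choose the lexicographically first pair $(y,v)$ that gives an open edge. List these pairs in increasing order of $i$ as $(y_1,v_1),\dots,(y_M,v_M)$. If $M\ge1$, define the gaps
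$$g_0=y_1,\qquad g_j=y_{j+1}-y_j-v_j\quad(1\le j<M),\qquad g_M=x-y_M-v_M.$$
The spacing of the cylinders gives $\sigma(g_j)\ge\ell$ and $|\pi(g_j)|\le3W$ for all $j$. Hence
$$|Ag_j|\le\sigma(g_j)+\frac{9W^2}{2\ell}=\sigma(g_j)+\frac{\gamma r}4.$$
If $M=0$, put $g_0=x$; the last bound still holds.

Condition on the states of all edges with displacement in $V_k$. They determine the chosen pairs, and they are independent of $\mathcal G_k$. By the triangle inequality, (13) and assumptions 1 and 2, the conditional mean of $D_{k+1}(\hat0,\hat x)$ is at most
$$\begin{aligned}\sum_{j=0}^Mf_k(g_j)+\sum_{j=1}^Mh_k(v_j)&\le\nu\sum_{j=0}^M\Big(\sigma(g_j)+\frac{\gamma r}2\Big)+\nu\sum_{j=1}^M\big(\sigma(v_j)-\gamma r\big)\\&=\nu\Big(|Ax|+\frac{\gamma r}2-M\frac{\gamma r}2\Big).\end{aligned}$$
Take expectations and use (14). Since $\gamma r/\ell=\gamma^2\delta/(72d\Lambda^2)$, the lemma follows with $c_*=c_2\gamma^2/(576d\Lambda^2)$. ∎

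The additive error $\gamma2^k$ in the conclusion is exactly the error allowed by assumption 1 at scale $k+2$. We can therefore iterate the lemma along every second scale.

### 3.2 Proof of (5)

Here $k_0=1$, $\hat x=x$ and $h_k\equiv1$. Take $A=I$, $\Lambda=1$ and $\gamma=1/(2\sqrt d)$. Put $\eta_k=\phi(\epsilon_k)/(2^dd!)$ and
$$\nu_1=\nu_2=\sqrt d,\qquad\nu_{k+2}=\nu_k(1-c_*\eta_k).$$
Since $\nu_{k+2}\ge\nu_k/2$, we have $\nu_k\gamma2^k\ge1$ for all $k\ge1$. We claim that
$$f_k(y)\le\nu_k\big(|y|+\gamma2^{k-2}\big)\qquad(k\ge1,\ y\in\mathbb Z^d). \tag{15}$$
For $k=1,2$ this follows from $f_k(y)\le\|y\|_1$.

Suppose (15) holds for $k$. Fix $y\ne0$, and put $w=y/|y|$ and
$$V=\{v\in V_k:\ w\cdot v\ge|v|/\sqrt d\}.$$
The average of $(w\cdot gv)^2$ over the $2^dd!$ signed permutations $g$ equals $|v|^2/d$, and $-I$ is a signed permutation. So every orbit in $V_k$ meets $V$. By lattice symmetry,
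$$2^{kd}\sum_{v\in V}p(v)\ge\frac{\epsilon_k}{2^dd!}\ge\eta_k^{1/\alpha}.$$
For $v\in V$ we also have $\nu_k(w\cdot v-\gamma2^k)\ge\nu_k\gamma2^k\ge1=h_k(v)$. Lemma 7 with $\nu=\nu_k$ and $\delta=\eta_k$, together with $f_{k+2}\le f_{k+1}$, gives (15) for $k+2$.

Apply (15) with $k=K+1$ and $k=K+2$, and take the geometric mean:
$$\mathbb ED(0,x)\le2|x|\sqrt{\nu_{K+1}\nu_{K+2}}=2\sqrt d\,|x|\prod_{k=1}^K(1-c_*\eta_k)^{1/2}.$$
This proves (5) and completes the proof of Theorem 2. ∎

### 3.3 Proof of Theorem 1(b)

**Step 1: the time constant.** By Kingman's subadditive ergodic theorem, for each $x\in\mathbb Z^d$ the ratio $D(\hat0,\widehat{nx})/n$ converges in $L^1$ to a constant $\mu(x)$. The function $\mu$ extends to a seminorm on $\mathbb R^d$, with $\mu\le\bar\nu|\cdot|$. Moreover,
$$\mathbb E\big|D(\hat0,\hat x)-\mu(x)\big|=o(|x|)\qquad(|x|\to\infty). \tag{16}$$
Indeed, given $\eta>0$, there is a finite subset of $\mathbb Z^d$ such that every large $x$ is within $\eta|x|$ of a positive integer multiple of one of its elements. By (12), both $\mu$ and the $L^1$-valued map $x\mapsto D(\hat0,\hat x)$ are $\bar\nu$-Lipschitz. So the left side of (16) is at most $2\bar\nu\eta|x|+o(|x|)$, and $\eta$ is arbitrary.

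**Step 2: a divergent direction.** For $U\subset\mathbb S^{d-1}$ let
$$\epsilon_k(U)=2^{kd}\sum_{v\in V_k,\ v/|v|\in U}p(v).$$
Call $u\in\mathbb S^{d-1}$ *divergent* if $\sum_k\phi(\epsilon_k(U))=\infty$ for every neighbourhood $U$ of $u$.

Since $(*)$ fails, $\sum_k\phi(\epsilon_k)=\infty$. If no direction were divergent, finitely many neighbourhoods with convergent sums would cover the sphere. This is impossible, because $\phi$ is nondecreasing and subadditive. So a divergent direction exists.

We will show that $\mu(u)=0$ for every divergent $u$. Suppose instead that $m:=\mu(u)>0$.

**Step 3: choice of constants.** Let $\vartheta=\mathbb P(0\in\mathcal C)>0$, and set
$$\gamma=\frac{\vartheta^2m}{8\bar\nu}\le\frac18,\qquad T=\log\frac{\bar\nu}m\ge0,\qquad\Lambda=e^{T/\gamma}.$$
Let $c_*=c_*(d,\gamma,\Lambda)$. For $t\ge0$, let $A_t$ be the linear map that multiplies $u$ by $e^{-t}$ and multiplies $u^\perp$ by $e^{t/\gamma}$. Then $\|A_t\|,\|A_t^{-1}\|\le\Lambda$ for $t\le T$.

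Choose a neighbourhood $U$ of $u$ such that every $u'\in U$ satisfies
$$|u'-u|\le\frac\gamma{2\Lambda},\qquad\mu(u')\ge\frac{3m}4.$$
The Harris–FKG inequality gives $\mathbb P(0,v\in\mathcal C)\ge\vartheta^2$. By $D_k\ge D$ and (16), uniformly in $k\ge k_0$,
$$h_k(v)\le1+f_k(v)-\mathbb E\big[D(\hat0,\hat v)\mathbf 1_{0,v\in\mathcal C}\big]\le f_k(v)-\vartheta^2\mu(v)+o(|v|).$$
Since $\vartheta^2m/2=4\gamma\bar\nu$, there is $k_1\ge k_0$ such that
$$h_k(v)\le f_k(v)-4\gamma\bar\nu|v|\qquad(k\ge k_1,\ v\in V_k,\ v/|v|\in U). \tag{17}$$

**Step 4: the iteration.** Let $P(k,t)$ be the statement
$$f_k(y)\le\bar\nu\big(|A_ty|+\gamma2^{k-2}\big)\quad\text{for all }y\in\mathbb Z^d.$$
By (12), $P(k,0)$ holds for all $k\ge k_0$. We claim that for $k\ge k_1$ and $0\le t\le T$,
$$P(k,t)\ \Longrightarrow\ P(k+2,t+\Delta),\qquad\text{where }\Delta=c_*\phi(\epsilon_k(U)). \tag{18}$$
Assume $P(k,t)$. Fix $x\ne0$, and put $w=A_tx/|A_tx|$ and $r=2^k$.

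*Case 1: $|w\cdot u|\ge1-\gamma$.* Since $f_{k+2}$ is even, we may assume $w\cdot u\ge1-\gamma$. Let $V=\{v\in V_k:v/|v|\in U\}$.

The function $y\mapsto|A_ty|-w\cdot A_ty$ is positively homogeneous and $2\Lambda$-Lipschitz. Its value at $u$ is $e^{-t}(1-w\cdot u)\le\gamma$. So its value at any $v\in V$ is at most $2\gamma|v|$. By (17) and $P(k,t)$, every $v\in V$ satisfies
$$h_k(v)\le\bar\nu\Big(w\cdot A_tv+2\gamma|v|+\frac{\gamma r}4-4\gamma|v|\Big)\le\bar\nu(w\cdot A_tv-\gamma r).$$
Lemma 7 therefore applies with $A=A_t$, $\nu=\bar\nu$ and $\delta=\phi(\epsilon_k(U))$. Since $|A_{t+\Delta}x|\ge e^{-\Delta}|A_tx|\ge(1-\Delta)|A_tx|$, it gives
$$f_{k+2}(x)\le f_{k+1}(x)\le\bar\nu\big(|A_{t+\Delta}x|+\gamma r\big).$$

*Case 2: $|w\cdot u|<1-\gamma$.* Put $\kappa=(w\cdot u)^2\le1-\gamma$. By convexity of the exponential,
$$\frac{|A_{t+\Delta}x|^2}{|A_tx|^2}=\kappa e^{-2\Delta}+(1-\kappa)e^{2\Delta/\gamma}\ge\exp\Big(2\Delta\Big(\frac{1-\kappa}\gamma-\kappa\Big)\Big)\ge1.$$
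The required bound follows from $f_{k+2}\le f_k$ and $P(k,t)$. This proves (18).

The sum $\sum_k\phi(\epsilon_k(U))$ diverges along even $k$ or along odd $k$. Start from $P(k,0)$ with $k\ge k_1$ of that parity, and iterate (18). After finitely many steps we obtain $P(k',t)$ for some $k'$ and some $t>T$.

Apply $P(k',t)$ to $ny$, divide by $n$ and let $n\to\infty$. This gives $\mu(y)\le\bar\nu|A_ty|$ on $\mathbb Z^d$, and hence on $\mathbb R^d$ by homogeneity and continuity. Therefore
$$m=\mu(u)\le\bar\nu e^{-t}<\bar\nu e^{-T}=m,$$
a contradiction. So $\mu(u)=0$.

**Step 5: conclusion.** Let $x_n$ be a lattice point nearest to $nu$. By (16), $D(\hat0,\hat x_n)/n\to0$ in $L^1$. Also $|\hat x_n|/n\to1$ in probability, since $\hat x_n-x_n$ has the law of $\hat0$. Both limits hold almost surely along a subsequence. If $0$ is connected to $\mathcal C$, then $D(0,\hat0)<\infty$, and so $D(0,\hat x_n)/|\hat x_n|\to0$ along that subsequence.

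If $p$ is lattice-symmetric, all images of $u$ under signed permutations are divergent. They span $\mathbb R^d$, so $\mu\equiv0$. Then (16) gives $\mathbb ED(\hat0,\hat x)=o(|x|)$. ∎

## 4. The supercritical phase and the corollary

### 4.1 Hypothesis (H) in the supercritical phase

Let $d\ge2$. Let $J\ge0$ be lattice-symmetric and irreducible, meaning that its support generates $\mathbb Z^d$. Let $p=1-e^{-\beta J}$, with $\beta$ larger than the percolation threshold $\beta_c(J)$. We use two results of Bäumler in this setting.

* [4, Theorem 1.3] If $J(v)=O(|v|^{-2d})$, then some finite-range truncation of $J$ percolates at $\beta$.
* [4, Theorem 1.1] If $J(v)=O(|v|^{-s})$ with $s>2d$, then $D(\hat0,\widehat{nx})/n$ converges in $L^1$ to a finite constant for each $x$. Here the hats denote closest points of the infinite cluster.

Suppose $J(v)=O(|v|^{-2d})$. Apply the first result at a parameter in $(\beta_c(J),\beta)$. It shows that, for large $k_0$, the truncated kernel $J\mathbf 1_{|v|<2^{k_0}}$ is strictly supercritical at $\beta$. For large $k_0$ this kernel is also irreducible, so its infinite cluster is unique by the Burton–Keane theorem.

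The second result, applied to the truncated kernel, shows that $\mathbb ED_{k_0}(\hat0,\widehat{ne_i})<\infty$ for all large $n$. Since $e_i=(n+1)e_i-ne_i$, stationarity and the triangle inequality give (H).

The full graph also has a unique infinite cluster. So in this setting, the event in Theorem 1(b) is simply that the cluster of $0$ is infinite.

### 4.2 Proof of Corollary 3

(i) We have $\epsilon_k\asymp\tau_k\asymp k^{-\rho}$ for large $k$. The first assertion follows from Theorem 1. For the second, apply (4) to $p$. Apply (5) to the smaller lattice-symmetric kernel $\min_gp(gv)$, where $g$ runs over signed permutations. Both exponents are of order $\sum_{1\le k\le K}k^{-2\rho/(d+1)}$, which gives the stated rates.

(ii) The kernel $p_\beta$ is lattice-symmetric. It satisfies $p_\beta(v)\asymp\beta|v|^{-2d}$, uniformly in $0<\beta\le1$ and $\|v\|_\infty\ge2$. So $\phi(\epsilon_k)\asymp\phi(\tau_k)\asymp\beta^\alpha$ whenever $2^k>\sqrt d$, with constants depending only on $d$. By [2, Theorem 1.1],
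$$1-\theta(\beta)=\lim_{|x|\to\infty}\frac{\log\big(|x|/\mathbb ED(0,x)\big)}{\log|x|}.$$
The claim now follows from Theorem 2.

(iii) Here $\epsilon_k\asymp2^{k(2d-s)}$, so the right side of (3) is $O(n^{2d-s})$. For the lower bound, fix $c\in(0,1]$ and let $n\ge2/c$. Any open edge $\{a,b\}$ with $\|a\|_1\le cn/2$ and $n\le|b|\le2n$ gives $D(0,b)\le c|b|$. The number of such pairs is of order $n^{2d}$, and each is open independently with probability of order $n^{-s}$. So one of them is open with probability of order $n^{2d-s}$. ∎
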